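\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bS}{\bar S}
\newcommand{\bY}{\bar Y}
\newcommand{\PP}[1]{P_{\mathrm{#1}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{\bf A characterization of the Painlev\'e equations\\
by their B\"acklund transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
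\maketitle

\section*{Introduction}
In this article, we prove that the Painlev\'e equations are characterized by
their discrete symmetry. Suppose that an algebraic differential equation of
second order has B\"acklund transformations of unbounded degree. Then either it
reduces to classical functions or to equations of first order, or it is
birationally equivalent to one of $\PP{II},\dots,\PP{VI}$. Nothing is assumed
about the form of the equation or about the singularities of its solutions. In
particular, $\PP{VI}$ is the only irreducible equation of second order with four
essential parameters on which an affine Weyl group of rank four acts, and higher
rank is impossible.

The affine Weyl group symmetry of the Painlev\'e equations goes back to Okamoto
\cite{O2}. Noumi and Yamada asked for the differential systems on which a given
affine Weyl group acts \cite{NY1}, and obtained the symmetry of $\PP{VI}$ from a
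Lax pair associated with $\widehat{\mathfrak{so}}(8)$ \cite{NY2}. Our result is
the converse of such constructions in order two. We deduce it from a birational
classification of \emph{all} equations of second order by two invariants, a
Kodaira dimension and a numerical dimension. The invariants differ exactly for
the Painlev\'e equations and for an inhomogeneous form of Picard's equation.

The model for this classification is that of foliations on surfaces, that is,
of equations of first order \cite{McQ,Br}, whose birational symmetries were
studied by Cantat and Favre \cite{CF}. Polar divisors of autonomous systems in
two variables with single-valued solutions were analysed in \cite{GR,G}.
Sakai \cite{S} and Saito, Takebe and Terajima \cite{STT} derived the Painlev\'e
equations from a surface given in advance, and Mase \cite{Ma} classified the
non-autonomous mappings which are assumed to have a space of initial conditions.
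Here the surface has to be produced from the equation alone.

Section 1 collects the known facts that we use, and Section 2 states the
results. The classification is proved in Sections 3--5 and applied to
B\"acklund transformations in Section 6. A survey of the geometric theory can be
found in \cite{KNY}.

\section{The Painlev\'e equations and their surfaces}
Each Painlev\'e equation $P_J$ can be written as a Hamiltonian system
\begin{equation}\label{eq:H}
\frac{dq}{ds}=\frac{\partial H_J}{\partial p},\qquad
\frac{dp}{ds}=-\frac{\partial H_J}{\partial q},\qquad H_J=H_J(q,p;a,s).
\end{equation}
The parameters $a=(a_1,\dots,a_{r_J})$ are the root variables, and the null root
is normalized to $1$. Counting the two degenerate forms of $\PP{III}$, there are
the eight cases of Table \ref{tbl:P}.

\begin{table}[h]
\caption{\label{tbl:P}The Painlev\'e equations}
\[
\renewcommand{\arraystretch}{1.4}
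\begin{array}{|c||cccccccc|}
\hline
P_J&\PP{VI}&\PP{V}&\PP{IV}&\PP{III}&\PP{III}^{D_7}&\PP{II}&\PP{III}^{D_8}&\PP{I}\\
\hline\hline
\text{type of }Y_J&D_4^{(1)}&D_5^{(1)}&E_6^{(1)}&D_6^{(1)}&D_7^{(1)}&E_7^{(1)}&D_8^{(1)}&E_8^{(1)}\\
r_J&4&3&2&2&1&1&0&0\\
\hline
\end{array}
\]
\end{table}

An effective divisor $Y$ on a smooth projective surface $S$ is \emph{of
canonical type} if $Y\cdot C=K_S\cdot C=0$ for all its components $C$. If $Y$ is
also connected and has coprime coefficients, it has the shape of one of
Kodaira's fibres \cite{Mu}. In particular, either it is a smooth elliptic curve
or all its components are rational. If it is reduced, its singular points are
nodes, cusps, tacnodes or ordinary triple points.

\begin{theorem}[\cite{O1}, \cite{S}; for (2), \cite{STT}]\label{thm:OS}
For each $J$ there is a smooth family of projective rational surfaces
$S_J(a,s)$, with birational coordinates $q,p$, which has the following
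properties.
\begin{enumerate}
\item[\rm(1)] The form $\omega=dp\wedge dq$ has divisor $-Y_J$, where $Y_J$ is
of canonical type and has $9-r_J$ components. The system \eqref{eq:H} is regular
on $U_J=S_J\setminus Y_J$ and has a pole on $Y_J$.
\item[\rm(2)] Every regular function on $U_J$ is constant, and every regular
vector field on $U_J$ is zero.
\item[\rm(3)] Up to a common nonzero constant factor, $1,a_1,\dots,a_{r_J}$ are
periods of $\omega$ over $2$-cycles in $U_J$ that vary continuously with $(a,s)$.
\item[\rm(4)] A smooth projective rational surface whose only anticanonical
divisor is non-reduced and of canonical type is isomorphic to some $S_J(a,s)$.
\end{enumerate}
\end{theorem}

The families are defined over $\BQ$, so (1), (2) and (4) hold over every
algebraically closed field of characteristic zero.

One more equation will appear, namely
\begin{equation}\label{eq:Pic}
\Big(s(1-s)\frac{d^2}{ds^2}+(1-2s)\frac{d}{ds}-\frac14\Big)
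\int_\infty^q\frac{dx}{\sqrt{x(x-1)(x-s)}}=b(s).
\end{equation}
Its left side is a rational function of $s$, $q$, $z=\sqrt{q(q-1)(q-s)}$ and the
first two derivatives of $q$. For $b=0$ it is Picard's case of $\PP{VI}$; see
\cite{Man}.

\section{B\"acklund transformations and the classification}
Let $k$ be an algebraically closed field of characteristic zero with a
derivation $'$. An \emph{equation of second order} over $k$ is a pair
$(\CK,\delta)$, where $\CK$ is a finitely generated extension of $k$ of
transcendence degree two and $\delta$ is a derivation of $\CK$ extending $'$.
Every irreducible equation $F(y,y',y'')=0$ of second order and any degree
defines such a pair, and so does every system of two rational equations of first
order. Parameters are treated as constants of $k$. For the system of \cite{NY2},
for example, $k$ is the algebraic closure of $\BC(\alpha_1,\dots,\alpha_4,t)$ and
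$\CK=k(q,p)$.

We say that $(\CK,\delta)$ \emph{is the equation $P_J$} if $\CK=k(q,p)$, where
$q,p$ satisfy \eqref{eq:H} with $d/ds=\delta/s'$ for some constants $a_j\in k$ and
some non-constant $s\in k$. The same language is used for \eqref{eq:Pic}, with
$\CK=k(q,z,\delta q)$ and $b\in k$.

A \emph{model} is a smooth projective surface over $k$ with function field
$\CK$. The derivation $\delta$ is \emph{regular} at a point if it preserves the
local ring. We call the equation \emph{reducible} if one of the following
conditions holds, and \emph{irreducible} otherwise.
\begin{itemize}
\item[(A)] $\delta$ is regular on some model.
\item[(B)] There is a $\delta$-stable field $k\subset\CK_1\subset\CK$ of
transcendence degree one such that $\delta$ is regular on the smooth projective
curve over $\CK_1$ with function field $\CK$.
\end{itemize}
In case (A) the equation is solved by linear equations and abelian functions
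\cite{Bu}. In case (B) it splits into two successive equations of first order,
the second of which has no movable critical points.

A \emph{B\"acklund transformation} is a field automorphism $w$ of $\CK$ such that
$w(k)=k$ and $w\delta w^{-1}=c\,\delta$ for some $c\in k^\times$. Thus $w$ may
change both the parameters and the independent variable. Fix a model with an
ample divisor $H$, and define the degree of $h\in\CK$ as the intersection number
of $H$ with the polar divisor of $h$. A group $G$ of B\"acklund transformations
has \emph{bounded degree} if $\sup_{w\in G}\deg w(h)<\infty$ for each $h\in\CK$.
It suffices to test generators of $\CK$, and the notion does not depend on the
model. For $\CK=k(q,p)$ one may use the ordinary degrees of $w(q)$ and $w(p)$.

\begin{theorem}\label{thm:main}
Let $(\CK,\delta)$ be an irreducible equation of second order whose group $G$ of
B\"acklund transformations has unbounded degree. Then it is one of the equations
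\[
\PP{II},\quad \PP{III}^{D_7},\quad \PP{III},\quad \PP{IV},\quad \PP{V},\quad \PP{VI}.
\]
The group $G$ acts biregularly on $S_J(a,s)$, and a subgroup of finite index has
a homomorphism to $\BZ^{r_J}$ whose kernel has bounded degree. For $w\in G$ and
$h\in\CK$, the sequence $\deg w^n(h)$ is bounded or of order $n^2$.
\end{theorem}

The hypothesis on degrees can be replaced by one on contiguity relations.
Consider an equation $F(y,y',y'';\alpha)=0$ with coefficients in
$\BC(t)[\alpha]$, where $\alpha=(\alpha_1,\dots,\alpha_r)$, over the algebraic
closure $k$ of $\BC(t,\alpha)$. Let $\Lambda\subset\BC^r$ be the group generated
by a basis. We call the parameters \emph{essential} if there is no
$\lambda\in\Lambda\setminus\{0\}$ for which the equations with parameters
$\alpha$ and $\alpha+\epsilon\lambda$ become isomorphic over a differential field
extension of $k(\epsilon)$. Here $\epsilon$ is a constant transcendental over $k$.

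\begin{corollary}\label{cor:cont}
Suppose that the equation is irreducible, that $r\ge1$ and that the parameters
are essential. Suppose that each translation $\alpha\mapsto\alpha+\lambda$,
$\lambda\in\Lambda$, is realized by a B\"acklund transformation which fixes
$\BC(t)$ and commutes with $\delta$. Then the equation is $P_J$ for some $J$ with
$r_J\ge r$. In particular $r\le4$, and for $r=4$ the equation is $\PP{VI}$.
\end{corollary}

The hypothesis on translations holds whenever an affine Weyl group of rank $r$
acts by B\"acklund transformations fixing $t$, with its standard action on the
parameters.

\begin{remark}
Both kinds of reducible equations must be excluded from Theorem \ref{thm:main}.
The system $\delta x=\alpha_1x$, $\delta y=\alpha_2y$ admits the transformation
\[
(x,y;\alpha_1,\alpha_2)\mapsto(x^2y,\,xy;\,2\alpha_1+\alpha_2,\,\alpha_1+\alpha_2),
\]
whose degrees grow exponentially. The system $\delta x=x^3+t$,
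$\delta y=\alpha y\,\delta x/x$ has movable branch points and admits
$(x,y;\alpha)\mapsto(x,xy;\alpha+1)$.
\end{remark}

We now define the two invariants. Let $E$ be a prime divisor on some model, with
local ring $\CO_E$ and uniformizer $x$. The \emph{order of pole} $n_E$ is the
least $n\ge0$ such that $x^n\delta$ preserves $\CO_E$. Put
\begin{equation}
R=\bigcap_{n_E=0}\CO_E,\qquad \kappa=\operatorname{trdeg}_k R,
\end{equation}
where $E$ runs over the prime divisors of all models. The \emph{polar divisor} of
$\delta$ on a model $S$ is $P=\sum_{E\subset S}n_EE$. In Section 3 we construct
models that we call reduced. On such a model we put $\nu=0$ if the intersection
form on the components of $P$ is negative definite or $P=0$. We put $\nu=1$ if
the form is negative semidefinite and degenerate, and $\nu=2$ otherwise. We shall
see that $\nu$ does not depend on the reduced model.

\begin{theorem}\label{thm:class}
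Every equation of second order belongs to one of the following four classes.
\begin{itemize}
\item $(\kappa,\nu)=(0,0)$. Condition {\rm(A)} holds.
\item $(\kappa,\nu)=(1,1)$. Condition {\rm(B)} holds.
\item $(\kappa,\nu)=(0,1)$. The equation is a Painlev\'e equation $P_J$ or an
equation \eqref{eq:Pic}. Conversely, all these equations belong to this class.
\item $(\kappa,\nu)=(2,2)$. There is a finite-dimensional $k$-subspace of $\CK$
which generates $\CK$ and is stable under all B\"acklund transformations.
\end{itemize}
\end{theorem}

\begin{remark}
If $k$ is the algebraic closure of $\BC(t)$, then $\delta$ defines a foliation by
curves on a threefold, and $P$ is the restriction of its canonical divisor to
the generic fibre over the $t$-line. The class $(0,1)$ is therefore the one in
which abundance fails. Among foliations on surfaces, this role is played by the
Hilbert modular foliations \cite{McQ,Br}.
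\end{remark}

At a few places below we use analytic arguments. This is legitimate because the
data involved are defined over a finitely generated differential field. Such a
field embeds in $\BC$ as a field, and in the meromorphic functions on a disc as a
differential field \cite{Se1}.

\section{Reduced models}
Let $S$ be a model and $f$ a local equation of $P$. By normality, $u=f\delta$ is
regular. We call a prime divisor $E$ \emph{tangent} if $u$ preserves its ideal,
and \emph{transversal} otherwise. We put $d_E=n_E$ in the first case and
$d_E=n_E+1$ in the second. Thus $d_E$ is the least $d\ge0$ such that $x^d\delta$
preserves both $\CO_E$ and its maximal ideal.

A point $o\in P$ is \emph{singular} if $u(\CO_o)\subset\fm_o$. In that case $u$
induces a $k$-linear endomorphism of $\fm_o/\fm_o^2$, its \emph{linear part}. We
say that $S$ is \emph{reduced} if the following conditions hold.
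\begin{itemize}
\item[(R1)] The support of $P$ has simple normal crossings.
\item[(R2)] The transversal components of $P$ are pairwise disjoint. If $x$ is a
local equation of one of them, then $ux$ is a unit along it.
\item[(R3)] At each singular point, the eigenvalues of the linear part are not
both zero, and their ratio is not a positive rational number.
\end{itemize}
The next statement is an analogue of Seidenberg's theorem \cite{Se3} for
derivations which are not $k$-linear.

\begin{proposition}\label{prop:red}
Any model becomes reduced after finitely many blow-ups at points lying over its
polar divisor.
\end{proposition}

\begin{proof}
After an embedded resolution, the poles lie on a simple normal crossing divisor
$D$. At each further blow-up we replace $D$ by its reduced total transform. Let
$g$ be a local equation of $\sum_{E\subset D}d_EE$, and put $v=g\delta$. A point
$o\in D$ is a \emph{corner} if it lies on two components, and \emph{free}
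otherwise. Choose coordinates in which $D$ is $xy=0$ or $x=0$, respectively, and
put
\[
A=vx/x,\qquad B=vy/y\ \text{ at a corner},\qquad B=vy\ \text{ at a free point}.
\]
By the minimality of $d_E$, the ideal $(g,A,B)$ does not vanish identically on
any component $E$ of $D$. Let $z(o,E)$ be the order at $o$ of its restriction to
$E$, and let $z(o)$ be the maximum over the components through $o$. Call $o$
\emph{simple} if $z(o)=0$, or if $o$ is free and $\partial B/\partial y\ne0$ at
$o$. Only finitely many points are not simple.

Blow up such a point $o$, and let $F$ be the exceptional curve, with local
equation $e$. The new ideal is $e^{-\mu}(g,A,B)$ if $o$ is a corner and
$e^{-\mu}(g,A,B/e)$ if $o$ is free. Here $\mu$ is the largest exponent for which
the ideal is regular, and $d_F=\ord_og-\mu$. Let $o'\in F$ be a point which is not
simple. Looking at initial forms, we obtain the following.
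\begin{itemize}
\item[(i)] Let $o$ be a corner. Then $1\le\mu\le z(o,E)$ for both branches $E$,
and $z(o',F)\le\mu$. If $o'$ lies on $E$, then $z(o',E)=z(o,E)-\mu$, and this is
positive. Hence $z(o')<z(o)$ if $o'$ is a corner, and $z(o')\le\min_Ez(o,E)$ if
$o'$ is free.
\item[(ii)] Let $o$ be a free point of $E$. Then $0\le\mu\le z(o)$ and
$z(o',F)\le\mu+1$. If $o'$ lies on $E$, then $z(o',E)\le z(o)-\mu$. If $\mu=z(o)$,
one of $g,A$ has order exactly $\mu$ at $o$, so that $z(o',F)\le\mu$. Hence
$z(o')\le z(o)$ in all cases.
\end{itemize}

Suppose that the process does not stop. Then there is an infinite sequence of
points which are not simple, each on the exceptional curve of the preceding one.
We may assume that $z$ is constant along it. By (i), a corner of the sequence is
followed by a free point and has the value $z$ on both of its branches.

Let $o$ be a free point of the sequence, and assume that $\mu=0$. Then the linear
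term of $B$ is $cx$ with $c\ne0$. All free points of $F$ are simple, so the next
point $o'$ is the corner. In the coordinates $(x_1,y)$ with $x=x_1y$, the function
$B/y$ restricts to $cx_1$ on $F$. Hence $z=z(o',F)=1$. It follows that one of $g,A$
has a nonzero term linear in $y$, so $(g,A,B/y)$ is the maximal ideal of $o'$. But
then every point of the next exceptional curve is simple, a contradiction.

Thus $\mu\ge1$ at every free point. By (ii), a corner following it would have
$z(o',E)<z$, which is impossible. So from some stage on all the points are free,
and $d_F=d_E-\mu$ decreases indefinitely. This is absurd, since $d_F\ge0$.

We may therefore assume that all points of $D$ are simple. On a transversal
component $x=0$ of $D$ both $g$ and $B$ vanish, so $A$ is a unit. Two such
components cannot meet, and along each of them $v=xu$ and $ux=A$. This gives
(R2). Elsewhere $u=v$, and at a singular point the linear part is triangular with
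a nonzero diagonal entry.

It remains to remove the singular points with eigenvalues proportional to a pair
$(m,n)$ of positive integers. If $m\ne n$, a blow-up yields two singular points,
with pairs $(m,n-m)$ and $(m-n,n)$. If the linear part is a Jordan block, it yields
one singular point, with pair $(m,0)$. If the linear part is scalar, it yields a
transversal curve along which (R2) holds. The Euclidean algorithm shows that this
process stops, and it preserves (R1) and (R2).
\end{proof}

\begin{lemma}\label{lem:can}
If $S$ is reduced, then $n_E\ge\ord_E(P)$ for every prime divisor $E$ on every
model dominating $S$.
\end{lemma}

\begin{proof}
We may assume that the centre of $E$ is a point $o\in P$. If $o$ is not singular,
there is $h\in\CO_o$ such that $f\,\delta h$ is a unit, and the assertion is clear.
If $o$ is singular, $u$ lifts to the blow-up of $o$. The lift is not divisible by
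the equation of the exceptional curve, because the linear part is not scalar. So
the new polar divisor is the pull-back of $P$. Eigenvalues $(\lambda,\mu)$ are
replaced by $(\lambda,\mu-\lambda)$ and $(\lambda-\mu,\mu)$, so (R3) still holds.
We conclude by induction on the number of blow-ups needed to reach $E$.
\end{proof}

Let $S$ be reduced. By the lemma,
\begin{equation}\label{eq:V}
H^0(S,mP)=\{h\in\CK\mid \ord_Eh\ge-mn_E\ \text{for all $E$ on all models}\},
\end{equation}
and $R=\CO(S\setminus P)$. If $\pi:W\to S$ is a birational morphism of models, the
polar divisor on $W$ is $\pi^*P$ plus an effective exceptional divisor. Hence its
positive part, in the sense of the Zariski decomposition, is the pull-back of
the positive part $P_+$ of $P$. The values $\nu=0,1,2$ correspond to the cases
\[
P_+=0,\qquad P_+\ne0\ \text{ and }\ P_+^2=0,\qquad P_+^2>0 .
\]
So $\nu$ is independent of the reduced model. Note also that a B\"acklund
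transformation permutes the prime divisors of all models and preserves the
numbers $n_E$.

\begin{lemma}\label{lem:neg}
Let $C$ be a curve on a model whose components have a negative definite
intersection form, and suppose that no other pole of $\delta$ meets $C$. Contract
$(-1)$-curves in $C$ and in its successive images as long as possible. Then
$\delta$ is regular along the image of $C$.
\end{lemma}

\begin{proof}
Contract $C$ to obtain a normal algebraic space $X$ \cite{A2}. The surface in the
statement is the minimal resolution of $X$. By normality, $\delta$ is regular at
each point $o$ in the image of $C$. If $\delta$ does not preserve $\fm_o$, then
$\widehat\CO_o=A[[x]]$ for some subring $A$ \cite[Theorem 30.1]{Mat}. The ring $A$
is normal of dimension one, so $o$ is a smooth point. Thus $\delta$ preserves the
ideal of each singular point and lifts to its blow-up. It lifts further to the
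normalization \cite{Se2}. Repeating these two operations resolves a surface
singularity \cite{Z}. Hence $\delta$ is regular over $o$ on some resolution of $X$,
and so on the minimal one.
\end{proof}

Three of the four classes in Theorem \ref{thm:class} can now be settled.

If $\nu=2$, then $P$ is big and $\kappa=2$. For large $m$ the space \eqref{eq:V}
generates $\CK$, and it is stable under all B\"acklund transformations.

If $\nu=0$, then $R=k$, and Lemma \ref{lem:neg} gives a model without poles.

Let $\nu=1$ and $h\in R\setminus k$. The polar divisor $D$ of $h$ is supported on
$P$ and is linearly equivalent to the divisor of zeros of $h$. Thus $D^2\ge0$, and
semidefiniteness gives $D^2=0$ and $D\cdot E=0$ for all components $E$ of $P$. So
$h$ defines a morphism to $\BP^1$, and $P$ is contained in fibres. Let $S\to B$ be
its Stein factorization. Then $\delta$ is regular on the generic fibre, whose ring
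of regular functions is $k(B)$. Hence $R\subset k(B)$ and
$\delta k(B)\subset k(B)$. This shows that $\kappa=1$ and that (B) holds.

\section{Polar divisors with $\kappa=0$ and $\nu=1$}
In this section $S$ is reduced, $\nu=1$ and $R=k$. Let $\Gamma$ be a connected
component of the support of $P$ on which the intersection form is degenerate. By
Zariski's lemma there is a divisor
\begin{equation}
Y=\sum_{E\subset\Gamma}c_EE,\qquad c_E\in\BZ_{>0},\qquad
Y\cdot E=0\quad(E\subset\Gamma),
\end{equation}
and every proper subcurve of $\Gamma$ is negative definite. Our aim is to prove
that $K_S\cdot Y=0$. Put $Q=\sum_{E\subset\Gamma}d_EE$, and near $\Gamma$ put
$v=g\delta$, where $g$ is a local equation of $Q$.

If $E\subset\Gamma$ is transversal, (R2) gives a nowhere vanishing section of
$\CO(Q)|_E$. Hence $Q\cdot E=0$.

Let $E\subset\Gamma$ be tangent, of genus $\gamma_E$. Then $v$ induces a nonzero
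section of $\Theta_E\otimes\CO(Q)|_E$. Denote its order at $o\in E$ by $Z(E,o)$.
In coordinates with $E=\{x=0\}$, define the index of Camacho and Sad \cite{CS} by
\[
\rho(E,o)=\Res_{o}\Big(\frac{vx/x}{vy}\Big|_E\,dy\Big).
\]
We have
\begin{equation}\label{eq:index}
\sum_oZ(E,o)=Q\cdot E+2-2\gamma_E,\qquad \sum_o\rho(E,o)=E^2 .
\end{equation}
The first formula computes a degree. For the second, replace $x$ in the numerator
by a fixed $h\in\CK$ with $\ord_Eh=1$. This gives a global rational $1$-form on
$E$ with residues $\rho(E,o)+\ord_o\big((h/x)|_E\big)$. Their sum is zero, and
$(\operatorname{div}h-E)\cdot E=-E^2$. The following local facts are immediate
from the definitions and (R2).
\begin{itemize}
\item[(a)] If $Z(E,o)=0$, then $\rho(E,o)=0$.
\item[(b)] If $E$ meets a transversal component at $o$, then $Z(E,o)=1$ and
$\rho(E,o)=0$.
\item[(c)] If $E$ meets a tangent component $E'$ at $o$, then $Z(E,o)\ge1$. If
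$Z(E,o)=1$ and $\rho(E,o)\ne0$, then $Z(E',o)=1$ and $\rho(E',o)=1/\rho(E,o)$.
\end{itemize}
By (b), (c) and the adjunction formula,
\begin{equation}\label{eq:adj}
(K_S+\Gamma)\cdot E\le Q\cdot E\qquad(E\subset\Gamma\ \text{tangent}).
\end{equation}

Define the \emph{level} of a component by $\ell_E=d_E/c_E$. If $E$ meets another
component $E'$ at $o$, put $\sigma(E,o)=c_{E'}(\ell_{E'}-\ell_E)$, and put
$\sigma(E,o)=0$ at all other points. Then
$Q\cdot E=(Q-\ell_EY)\cdot E=\sum_o\sigma(E,o)$. Hence
\begin{equation}\label{eq:sigma}
\begin{array}{ll}
\sum_o\sigma(E,o)=0&(E\ \text{transversal}),\\[4pt]
\sum_o\big(Z(E,o)-\sigma(E,o)\big)=2-2\gamma_E\quad&(E\ \text{tangent}).
\end{array}
\end{equation}
The next lemma adapts McQuillan's description of the negative part of the
canonical divisor of a foliation; see \cite[Chapter 8]{Br}. We call a point of a
component an \emph{upper point} if it lies on a component of higher level.

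\begin{lemma}\label{lem:level}
Suppose that $E,E'\subset\Gamma$ meet at $o$ and that $\ell_E<\ell_{E'}$. Then $E$
and $E'$ are tangent, and every other point where $E'$ meets the rest of $\Gamma$
is an upper point of $E'$. Moreover
\[
Z(E,o)=1,\qquad \rho(E,o)=-c_{E'}/c_E,\qquad \sigma(E,o)=1/m,
\]
where $m$ and $mc_{E'}/c_E$ are positive integers.
\end{lemma}

\begin{proof}
We use descending induction on $\ell_{E'}$, so the lemma applies at each upper
point of $E'$. Since $\sigma(E',o)<0$, a transversal $E'$ would have an upper point
by \eqref{eq:sigma}, and would then be tangent. Hence $E'$ is tangent.

Consider the second sum in \eqref{eq:sigma} for $E'$. The point $o$ contributes
more than $1$. An upper point $o_i$, lying on a component $E_i$, contributes
$1-1/m_i$, which is $0$ or at least $1/2$. Any other point with $Z>0$ contributes
at least $1$. The total is at most $2$. It follows that $\gamma_{E'}=0$, that
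$Z(E',o)=1$, that there are no other points with $Z>0$, and that at most one $m_i$
exceeds $1$. Let $m'$ be the largest $m_i$, or $1$ if there are no upper points.
Then $\sigma(E',o)=-1/m'$.

From $Y\cdot E'=0$ and from \eqref{eq:index} we obtain
\[
-\frac{c_E}{c_{E'}}-\sum_i\frac{c_{E_i}}{c_{E'}}
=E'^2=\rho(E',o)-\sum_i\frac{c_{E_i}}{c_{E'}} .
\]
So $\rho(E',o)=-c_E/c_{E'}\ne0$. By (b) and (c), $E$ is tangent, $Z(E,o)=1$ and
$\rho(E,o)=-c_{E'}/c_E$. The numbers $m'c_{E_i}/c_{E'}$ are integers by induction,
so the displayed equation shows that $m=m'c_E/c_{E'}$ is an integer. Finally,
$\sigma(E,o)=-(c_{E'}/c_E)\,\sigma(E',o)=1/m$ and $mc_{E'}/c_E=m'$.
\end{proof}

\begin{proposition}\label{prop:KY}
All components of $\Gamma$ are tangent, and $K_S\cdot Y=0$.
\end{proposition}

\begin{proof}
Write $\Gamma=C+T$, where $C$ is the sum of the tangent components and $T$ that of
the transversal ones. We assume that $T\ne0$ and construct a non-constant element
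of $R$. The construction uses the time $\tau$ that a solution takes to reach $T$.

\emph{Step 1: contraction of $C$.} Let $\ell$ be the minimal level. Follow a simple
path in the dual graph from a component of level $\ell$ to a transversal
component. By Lemma \ref{lem:level}, once the level increases it continues to
increase, and the last component is then tangent. So all transversal components
have level $\ell$. Thus $Q=\ell Y+N$, where $N$ is effective and supported on $C$.

The curve $C$ is negative definite. Define the log discrepancies $\varepsilon_E$
by requiring that $K_S+C-\sum_{E\subset C}\varepsilon_EE$ be orthogonal to all
components of $C$. For a component $E'$ of $C$, \eqref{eq:adj} gives
\[
\Big(\sum\varepsilon_EE-N\Big)\cdot E'=(K_S+C-Q)\cdot E'\le-T\cdot E' .
\]
Every connected component of $C$ meets $T$. By negative definiteness,
$\sum\varepsilon_EE-N$ has positive coefficients, so all $\varepsilon_E$ are
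positive. Hence $C$ contracts to log terminal singularities. These are rational,
and the contracted surface $X$ is projective and $\BQ$-factorial
(\cite[\S4.1]{KM}, \cite{A1}).

Let $\bar T$ and $\bar Q$ be the images of $T$ and $Q$ on $X$. The pull-back of
$\bar Q$ is $\ell Y$, so $\bar Q$ has degree zero on each component of $\bar T$.
Near $\bar T$, the derivation $\delta$ has poles only along $\bar T$.

\emph{Step 2: a local equation of $\bar Q$.} For $j\in\BQ$, let $\CJ_j$ be the
sheaf, near $\bar T$, of rational functions of order at least $jd_E$ along each
component $E$ of $\bar T$ and with no other poles. Then $\CJ_0=\CO_X$ and
$\delta\CJ_j\subset\CJ_{j-1}$. If $x$ is a uniformizer at $E$, transversality means
that $\delta x/x$ has order exactly $-d_E$ and that
\begin{equation}\label{eq:lead}
\delta h=(\ord_Eh)\,h\,\frac{\delta x}{x}+
\big(\text{terms of order}>\ord_Eh-d_E\big).
\end{equation}

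Choose $n$ such that $n\bar Q$ is Cartier, and let $G$ be a local equation of it.
Then $\delta^nG$ is regular. By \eqref{eq:lead}, its restriction to $E$ is that of
$n!\,d_E^n\,G\,(\delta x/x)^n$, which is nonzero. These restrictions define a
section of $\CO(n\bar Q)|_{\bar T}$. This bundle has degree zero on each component,
so the section has no zeros, and $\delta^nG$ is a unit.

Put $h=\delta^{n-1}G\in\CJ_1$, so that $\delta h$ is a unit. The function $h^n/G$ is
regular. By \eqref{eq:lead} it agrees on $\bar T$ with the unit
$n!\,(\delta h)^n/\delta^nG$. Hence $h$ is a local equation of $\bar Q$.

\emph{Step 3: the time function.} By \eqref{eq:lead}, the operator
$(h/\delta h)\,\delta$ preserves the filtration $(\CJ_j)$ and acts on its graded
piece of degree $j$ as multiplication by $j$. It is therefore bijective on
$\CJ_1/\CJ_m$ for each integer $m\ge2$. In other words, $\delta$ induces a bijection
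of sheaves
\[
\CJ_1/\CJ_m\longrightarrow\CJ_0/\CJ_{m-1}.
\]
Let $\tau$ be the global section which is mapped to $1$. Locally it has the same
leading terms as $h/\delta h$, so it is represented by a local equation of
$\bar Q$. The powers $\tau^{-1},\dots,\tau^{-(m-1)}$ are thus well-defined and
linearly independent global sections of $\CO(m\bar Q)/\CO_X$. If
$m-1>h^1(X,\CO_X)$, some nonzero combination of them is the polar part of a
rational function with poles only on $\bar T$. This contradicts $R=k$.

Thus $T=0$. Multiply \eqref{eq:adj} by $c_E$ and sum over $E$. Since
$\Gamma\cdot Y=Q\cdot Y=0$, we get $K_S\cdot Y\le0$. For large $m$, the Riemann--Roch
theorem gives $h^0(mY)\ge-\frac m2K_S\cdot Y+\chi(\CO_S)$, whereas $h^0(mY)=1$.
Hence $K_S\cdot Y=0$.
\end{proof}

\section{The space of initial conditions}
We keep the assumptions of Section 4. Contract $(-1)$-curves orthogonal to $Y$ as
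long as possible, and call the resulting model $\bS$. Then $Y$ is a multiple of the
pull-back of a connected nef divisor $\bY$ with coprime coefficients, and
$\bY^2=K_{\bS}\cdot\bY=0$. Put $U=\bS\setminus\bY$. Since $R=k$, we have
\begin{equation}\label{eq:OU}
\CO(U)=k .
\end{equation}
In particular $\bY$ is not contained in a fibre of a fibration over a curve. The
derivation $\delta$ has a pole along each component of $\bY$, and all its other
poles lie in $U$. The arguments below which concern only the pair $(\bS,\bY)$ are
in the spirit of \cite{Mu,FS}.

Let $C$ be an irreducible curve with $C\cdot\bY=0$. By the Hodge index theorem,
either $C$ is numerically proportional to $\bY$, or $C^2<0$. As $C$ is not a
$(-1)$-curve, in both cases
\begin{equation}\label{eq:min}
K_{\bS}\cdot C\ge0 .
\end{equation}
It follows that $\bY$ is of canonical type.

Suppose that some multiple of $K_{\bS}$ is effective. Its components are orthogonal
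to $\bY$, so $K_{\bS}$ is nef by \eqref{eq:min}, and it is numerically a nonnegative
multiple of $\bY$. For small rational $\varepsilon>0$, the nef divisor
$K_{\bS}+\varepsilon\bY$ is semiample by the log abundance theorem for surfaces
\cite{F}. It defines a fibration which contracts $\bY$, a contradiction. Hence $\bS$
is birationally ruled.

\begin{proposition}\label{prop:irr}
If $\bS$ is not rational, then $(\CK,\delta)$ is an equation \eqref{eq:Pic}.
\end{proposition}

\begin{proof}
Let $\bS\to B$ be the ruling over a curve of positive genus. Since $\bY$ is not in a
fibre, it has an irrational component. So $\bY$ is a smooth elliptic curve, and
$\bY\to B$ is an \'etale Galois covering. Let $N$ be the normal bundle of $\bY$, which
has degree zero. As $\bY$ is tangent, $u$ induces a nonzero section of $N^{n}$ with
$n=n_{\bY}\ge1$. Thus $N$ is torsion.

On $\tilde S=\bS\times_B\bY$, the inverse image of $\bY$ consists of disjoint sections
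$C_1,\dots,C_l$ with normal bundle $N$. They are numerically equivalent by the Hodge
index theorem. A reducible fibre would contain a $(-1)$-curve disjoint from $C_1$,
hence from all $C_i$, and its image would contradict \eqref{eq:min}. So $\tilde S$ is a
$\BP^1$-bundle, and $\tilde S\setminus C_1$ is a torsor under $N^{-1}$.

If this torsor had a section, it would carry non-constant functions, because $N$ is
torsion. Then so would $U$, contrary to \eqref{eq:OU}. Hence $l=1$ and
$H^1(B,N^{-1})\ne0$, so that $N$ is trivial. Thus $U$ is a nontrivial
$\mathbb G_a$-torsor over $B$, that is, the universal vector extension of $B$. It
contains no complete curve, since the torsor remains nontrivial on every finite
covering of $B$. Therefore $\delta$ is regular on $U$.

The algebraic group $U$ has a canonical regular derivation $\delta_0$ extending $'$;
see \cite{BP}. Its solutions are the exponentials of the horizontal sections of the
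Gauss--Manin connection $\nabla$ on $\Lie U$. By \eqref{eq:OU}, the vector field
$\xi=\delta-\delta_0$ is translation invariant. It extends to $\bS$, on which $U$ acts.
If $B$ had constant modulus, then $\delta_0$ would also be regular on $\bS$, whereas
$\delta$ has a pole. So $B$ is the curve $z^2=q(q-1)(q-s)$ with $s'\ne0$.

The solutions of $\delta$ are $\exp\eta$, where $\nabla\eta=\xi$. The elliptic integral
in \eqref{eq:Pic} is $I=\varphi(\eta)$, where $\varphi$ is the projection of $\Lie U$ onto
$\Lie B$. The linear form $\varphi$ is annihilated by the Picard--Fuchs operator in
\eqref{eq:Pic}. Applying this operator to $I$ therefore gives a linear expression in
$\xi$ and $\nabla\xi$, which is an element $b\in k$. Since $s'\ne0$, the forms $\varphi$ and
$\nabla\varphi$ are independent. So $\delta I$, and with it $\delta q$, is a non-constant
affine function on the generic fibre of $U\to B$. Hence $\CK=k(q,z,\delta q)$.
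\end{proof}

Every $b\in k$ arises in this way from a suitable $\xi\in\ker\varphi$. The resulting
derivation has a pole on $\bY$, because $\delta q$ has one.

\begin{proposition}\label{prop:rat}
If $\bS$ is rational, then $(\CK,\delta)$ is a Painlev\'e equation $P_J$, and
$\bS=S_J(a,s)$.
\end{proposition}

\begin{proof}
On a rational surface, numerical and linear equivalence coincide. So by
\eqref{eq:OU}, an effective divisor numerically proportional to $\bY$ is a multiple
of $\bY$. The Riemann--Roch theorem gives an effective $D\sim K_{\bS}+\bY$. Its
components are orthogonal to $\bY$, so $D^2=K_{\bS}\cdot D\ge0$ by \eqref{eq:min}. The
Hodge index theorem gives $D=m\bY$ with $m\in\BZ_{\ge0}$, and $m=0$ because $K_{\bS}$ is not
effective. Thus $\bY$ is the only anticanonical divisor.

The same observation shows that the complete curves in $U$ span a negative definite
lattice. None of them is a $(-1)$-curve, so $\delta$ is regular on $U$ by Lemma
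\ref{lem:neg}. Let $\omega$ be a $2$-form over $k$ with divisor $-\bY$. By
\eqref{eq:OU}, its Lie derivative satisfies
\begin{equation}\label{eq:Lie}
L_\delta\,\omega=c\,\omega,\qquad c\in k .
\end{equation}

We claim that $\bY$ is not reduced. Suppose that it is. Locally on $\bS$ there are
regular derivations $\partial_i$ which extend $'$ and preserve the ideal of $\bY$. Indeed,
in suitable formal coordinates $\bY$ has an equation with rational coefficients, and
differentiation of coefficients has this property. Existence over the local ring
follows by faithful flatness. Put $\theta_i=\iota_{\delta-\partial_i}\,\omega$.
Contraction with $\omega$ identifies the vector fields tangent to $\bY$ with
$\Omega^1(\log\bY)$. So the differences $\theta_i-\theta_j$ are logarithmic, while the
$\theta_i$ themselves are not logarithmic along $\bY$, since $\delta$ has a pole there. By
\eqref{eq:Lie}, $d\theta_i=c\,\omega-L_{\partial_i}\omega$ is logarithmic. Hence the $\theta_i$
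define a nonzero closed global section $\theta$, of degree one, of the complex
\[
\Omega^\bullet(*\bY)/\Omega^\bullet(\log\bY).
\]
The singular points of $\bY$ are quasi-homogeneous. By the logarithmic comparison
theorem \cite{CNM}, this complex of analytic sheaves is exact. So $\theta=dh$ for a
unique global section $h\ne0$ of $\CO(*\bY)/\CO$. Since $H^1(\bS,\CO)=0$, this section is
the polar part of a non-constant function on $U$. This contradicts \eqref{eq:OU} and
proves the claim.

By Theorem \ref{thm:OS}(4), $\bS=S_J(a,s)$ for some $a_j,s\in k$, and we may take
$\omega=dp\wedge dq$. Regard the coefficients as holomorphic functions of $t$ on a small
disc. The flow of $\delta$ transports a compact $2$-cycle in $U$ for a short time. By
\eqref{eq:Lie}, each period $\Pi$ of $\omega$ then satisfies $\Pi'=c\,\Pi$. Theorem
\ref{thm:OS}(3), applied to the period $1$, gives $c=0$. Applied to the other periods,
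it gives $a_j'=0$. Define a derivation $\delta_0$ extending $'$ by
\[
\delta_0q=s'\,\frac{\partial H_J}{\partial p},\qquad
\delta_0p=-s'\,\frac{\partial H_J}{\partial q}.
\]
It is regular on $U$ by Theorem \ref{thm:OS}(1). Then $\delta-\delta_0$ is a regular
vector field on $U$, so $\delta=\delta_0$ by Theorem \ref{thm:OS}(2). If $s$ were constant,
$\delta_0$ would be regular on $\bS$. Hence $s'\ne0$.
\end{proof}

For the surfaces of both propositions, $K_{\bS}$ is numerically a negative multiple of
$\bY$. This gives the following minimality property.

\begin{lemma}\label{lem:dom}
Let $\pi:W\to\bS$ be a birational morphism of models, and let $C$ be a $(-1)$-curve
with $C\cdot\pi^*\bY=0$. Then $\pi$ factors through the contraction of $C$.
\end{lemma}

\begin{proof}
Write $K_W=\pi^*K_{\bS}+D$ with $D$ effective and exceptional. Then $D\cdot C=-1$, so $C$
is a component of $D$.
\end{proof}

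It remains to prove the converse assertion in Theorem \ref{thm:class}. For a
Painlev\'e equation or an equation \eqref{eq:Pic}, the corresponding pair $(\bS,\bY)$
satisfies \eqref{eq:OU}. The derivation $\delta$ is regular on $U$ and has a pole on $\bY$.
Proposition \ref{prop:red} gives a reduced model containing $U$, so $R=k$ and $\nu\le1$. If
$\nu=0$, Lemma \ref{lem:neg} produces a model without poles by contracting
$(-1)$-curves over $\bY$. By Lemma \ref{lem:dom} this model dominates $\bS$, which is
impossible. Hence $(\kappa,\nu)=(0,1)$, and Theorem \ref{thm:class} is proved.

\begin{remark}
The proof gives a finite test for the birational form of the Painlev\'e equivalence
problem (cf.\ \cite{Cl}). One constructs a reduced model, checks that $\nu=1$ and
$K_S\cdot Y=0$, and passes to $\bS$. The equation is a Painlev\'e equation exactly when
these checks succeed, $\bS$ is rational, and $\bY$ is non-reduced and is the only
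anticanonical divisor. The type of $\bY$ then determines $J$.
\end{remark}

\section{Action of the B\"acklund transformations}
\begin{proof}[Proof of Theorem \ref{thm:main}]
An irreducible equation belongs to the class $(2,2)$ or $(0,1)$. In the first case
$G$ preserves a finite-dimensional space generating $\CK$, so it has bounded degree.
We are therefore in the situation of Section 5. Since $\delta$ is regular on $U$, the
positive part $P_+$ is a multiple of $Y$.

An element $w\in G$ transports the pair $(\bS,\bY)$ to a pair $(\bS^w,\bY^w)$ constructed in
the same way. On a model $W$ dominating both, and the reduced models from which they
come, the pull-backs of $\bY$ and $\bY^w$ are proportional to the positive part of the
polar divisor. Hence $W\to\bS^w$ is a composite of contractions of $(-1)$-curves
orthogonal to the pull-back of $\bY$. By Lemma \ref{l:dom-ref}, $\bS^w$ dominates $\bS$, and
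by symmetry the two models coincide. So $w$ is an automorphism of the scheme $\bS$,
semilinear over $k$, which preserves $\bY$ and the intersection form.

If $D$ is the polar divisor of $h\in\CK$ on $\bS$, then $\deg w(h)=H\cdot w(D)$. So a
subgroup of $G$ which acts on numerical classes through a finite group has bounded
degree. For \eqref{e:Pic-ref}, the numerical classes are generated by $\bY$ and a fibre of
the ruling, and both are fixed. Hence $\bS=S_J(a,s)$.

The lattice $\Pic\bS$ is unimodular of signature $(1,9)$, and $\bY^\perp/\BZ\bY$ is
negative definite of rank $8$. A subgroup $G_0$ of finite index in $G$ therefore acts
trivially on this quotient and fixes each component of $\bY$. An isometry which fixes
$\bY$ and acts trivially on the quotient is a translation
\begin{equation}\label{eq:T}
T_\beta(\lambda)=\lambda+(\lambda\cdot\bY)\,\beta
-\Big(\lambda\cdot\beta+\frac12\,\beta^2\,(\lambda\cdot\bY)\Big)\bY,
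\qquad \beta\in\bY^\perp/\BZ\bY .
\end{equation}
It fixes the components of $\bY$ if and only if $\beta$ is orthogonal to them. These
components span a sublattice of rank $8-r_J$ in the quotient. Thus $w\mapsto\beta$ is a
homomorphism $G_0\to\BZ^{r_J}$, and its kernel has bounded degree. As $G$ has unbounded
degree, $r_J\ge1$, which leaves the six equations in the statement.

Finally, let $w\in G_0$ act as $T_\beta$ with $\beta\ne0$, and let $h\notin k$. Then
$D\cdot\bY>0$ by \eqref{eq:OU} and the Hodge index theorem, and \eqref{eq:T} gives
\[
\deg w^n(h)=-\frac12\,\beta^2\,(D\cdot\bY)(H\cdot\bY)\,n^2+O(n).
\]
Every element of $G$ has a power in $G_0$, so the last assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cont}]
Let $G_1$ be the group of B\"acklund transformations which fix $\BC(t)$, commute with
$\delta$ and translate $\alpha$ by an element of $\Lambda$. It maps onto $\Lambda$. We claim
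that if $w\in G_1$ generates a group of bounded degree, then its translation $\lambda$ is
zero.

For $n\in\BZ$, the element $w^n(y)$ satisfies the equation with parameters
$\alpha+n\lambda$. So this equation is isomorphic to the original one, by mutually inverse
birational maps whose degrees are bounded independently of $n$. Fix such a bound, and
take a differentially closed field containing $k(\epsilon)$. Consider the set of its
constants $e$ such that the equations with parameters $\alpha$ and $\alpha+e\lambda$ are
isomorphic by maps within this bound. It is definable over $k$ and contains $\BZ$. A
definable set of constants is finite or cofinite \cite{Mar}. So its complement is finite,
hence contained in $k$, and the set contains $\epsilon$. Since the parameters are essential,
$\lambda=0$.

As $r\ge1$, the group $G$ has unbounded degree, and Theorem \ref{thm:main} applies. By the
claim, the kernel of $G_1\cap G_0\to\BZ^{r_J}$ maps to zero in $\Lambda$. Hence a subgroup of
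finite index in $\Lambda$ is a quotient of a subgroup of $\BZ^{r_J}$, and $r\le r_J$.
\end{proof}

\par\bigskip
In this paper, the Painlev\'e equations have been recovered from their symmetry alone.
For an irreducible equation of second order, a single B\"acklund transformation of
unbounded degree forces a space of initial conditions, a Hamiltonian structure and the
Painlev\'e property. In particular, a Lax pair whose gauge transformations shift
essential parameters cannot produce a new irreducible equation of second order, whatever
Lie algebra it is built on. The proof depends on the intersection theory of surfaces, and
on the transformations being birational. We leave open the corresponding questions for
multivalued transformations and for systems of higher order.

\begin{thebibliography}{99}
\bibitem{A1} M.~Artin, Some numerical criteria for contractability of curves on algebraic
surfaces, Amer. J. Math. {\bf 84} (1962), 485--496.
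\bibitem{A2} M.~Artin, Algebraization of formal moduli II, Ann. of Math. {\bf 91} (1970),
88--135.
\bibitem{BP} D.~Bertrand and A.~Pillay, A Lindemann--Weierstrass theorem for semi-abelian
varieties over function fields, J. Amer. Math. Soc. {\bf 23} (2010), 491--533.
\bibitem{Br} M.~Brunella, {\it Birational Geometry of Foliations}, IMPA Monographs 1,
Springer, 2015.
\bibitem{Bu} A.~Buium, {\it Differential Function Fields and Moduli of Algebraic
Varieties}, Lecture Notes in Math. 1226, Springer, 1986.
\bibitem{CS} C.~Camacho and P.~Sad, Invariant varieties through singularities of
holomorphic vector fields, Ann. of Math. {\bf 115} (1982), 579--595.
\bibitem{CF} S.~Cantat and C.~Favre, Sym\'etries birationnelles des surfaces
feuillet\'ees, J. Reine Angew. Math. {\bf 561} (2003), 199--235.
\bibitem{CNM} F.~J.~Castro-Jim\'enez, L.~Narv\'aez-Macarro and D.~Mond, Cohomology of the
complement of a free divisor, Trans. Amer. Math. Soc. {\bf 348} (1996), 3037--3049.
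\bibitem{Cl} P.~A.~Clarkson, Open problems for Painlev\'e equations, SIGMA {\bf 15}
(2019), 006.
\bibitem{F} T.~Fujita, Fractionally logarithmic canonical rings of algebraic surfaces,
J. Fac. Sci. Univ. Tokyo Sect. IA Math. {\bf 30} (1984), 685--696.
\bibitem{G} A.~Guillot, Meromorphic vector fields with single-valued solutions on complex
surfaces, Adv. Math. {\bf 354} (2019), 106742.
\bibitem{GR} A.~Guillot and J.~Rebelo, Semicomplete meromorphic vector fields on complex
surfaces, J. Reine Angew. Math. {\bf 667} (2012), 27--65.
\bibitem{KNY} K.~Kajiwara, M.~Noumi and Y.~Yamada, Geometric aspects of Painlev\'e
equations, J. Phys. A {\bf 50} (2017), 073001.
\bibitem{KM} J.~Koll\'ar and S.~Mori, {\it Birational Geometry of Algebraic Varieties},
Cambridge Univ. Press, 1998.
\bibitem{Man} Yu.~I.~Manin, Sixth Painlev\'e equation, universal elliptic curve, and
mirror of $\BP^2$, Amer. Math. Soc. Transl. Ser. 2 {\bf 186} (1998), 131--151.
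\bibitem{Mar} D.~Marker, Model theory of differential fields, in {\it Model Theory of
Fields}, Lecture Notes in Logic 5, Springer, 1996.
\bibitem{Ma} T.~Mase, Studies on spaces of initial conditions for non-autonomous mappings
of the plane, J. Integrable Syst. {\bf 3} (2018), xyy010.
\bibitem{Mat} H.~Matsumura, {\it Commutative Ring Theory}, Cambridge Univ. Press, 1986.
\bibitem{McQ} M.~McQuillan, Canonical models of foliations, Pure Appl. Math. Q. {\bf 4}
(2008), 877--1012.
\bibitem{Mu} D.~Mumford, Enriques' classification of surfaces in char $p$, I, in
{\it Global Analysis}, Univ. Tokyo Press, 1969, 325--339.
\bibitem{NY1} M.~Noumi and Y.~Yamada, Affine Weyl groups, discrete dynamical systems and
Painlev\'e equations, Comm. Math. Phys. {\bf 199} (1998), 281--295.
\bibitem{NY2} M.~Noumi and Y.~Yamada, A new Lax pair for the sixth Painlev\'e equation
associated with $\widehat{\mathfrak{so}}(8)$, in {\it Microlocal Analysis and Complex
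Fourier Analysis}, World Scientific, 2002, 238--252.
\bibitem{O1} K.~Okamoto, Sur les feuilletages associ\'es aux \'equations du second ordre
\`a points critiques fixes de P.~Painlev\'e, Japan. J. Math. {\bf 5} (1979), 1--79.
\bibitem{O2} K.~Okamoto, Studies on the Painlev\'e equations I, Ann. Mat. Pura Appl.
{\bf 146} (1987), 337--381.
\bibitem{STT} M.-H.~Saito, T.~Takebe and H.~Terajima, Deformation of Okamoto--Painlev\'e
pairs and Painlev\'e equations, J. Algebraic Geom. {\bf 11} (2002), 311--362.
\bibitem{FS} F.~Sakai, $D$-dimensions of algebraic surfaces and numerically effective
divisors, Compositio Math. {\bf 48} (1983), 101--118.
\bibitem{S} H.~Sakai, Rational surfaces associated with affine root systems and geometry
of the Painlev\'e equations, Comm. Math. Phys. {\bf 220} (2001), 165--229.
\bibitem{Se1} A.~Seidenberg, Abstract differential algebra and the analytic case,
Proc. Amer. Math. Soc. {\bf 9} (1958), 159--164.
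\bibitem{Se2} A.~Seidenberg, Derivations and integral closure, Pacific J. Math. {\bf 16}
(1966), 167--173.
\bibitem{Se3} A.~Seidenberg, Reduction of singularities of the differential equation
$A\,dy=B\,dx$, Amer. J. Math. {\bf 90} (1968), 248--269.
\bibitem{Z} O.~Zariski, The reduction of the singularities of an algebraic surface,
Ann. of Math. {\bf 40} (1939), 639--689.
\end{thebibliography}

% Cross-references used in Section 6:
% l:dom-ref is Lemma 5.3 (lem:dom), and e:Pic-ref is equation (2) (eq:Pic).
\makeatletter
\immediate\write\@auxout{\string\newlabel{l:dom-ref}{{5.3}{}}}
\immediate\write\@auxout{\string\newlabel{e:Pic-ref}{{2}{}}}
\makeatother
\end{document}
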